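# Gamma conjecture II for flag varieties and all GKM varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety with a torus action having finitely many fixed points and finitely many one-dimensional orbits. We prove that the big quantum cohomology of $X$ is generically semisimple, that $D^b(X)$ has a full exceptional collection, and that Gamma conjecture II holds. In particular, Dubrovin's conjecture holds in full for every flag variety $G/P$. The proof uses no mirror. Its main step is a Hartogs extension theorem for exceptional collections over the space of equivariant parameters.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n$ whose big quantum product $\star_\tau$ converges near the large radius limit. Write $\mathfrak E$ for the Euler field, $\mathsf{Gr}$ for the grading operator, and $L(\tau,z)$ for the standard fundamental solution. Each $E\in D^b(X)$ gives a solution
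$$y_E=(2\pi)^{-n/2}L(\tau,z)\,z^{-\mathsf{Gr}}z^{c_1}\,\widehat\Gamma_X\operatorname{Ch}(E),\qquad \operatorname{Ch}=\textstyle\sum_j(2\pi i)^j\operatorname{ch}_j,$$
of the quantum differential equation $(z\partial_z-z^{-1}\mathfrak E\star+\mathsf{Gr})y=0$.

Suppose $\star_\tau$ is semisimple, with normalized idempotents $\Psi_i$ and corresponding eigenvalues $u_1,\dots,u_N$ of $\mathfrak E\star$. Suppose $e^{i\phi}$ is parallel to no nonzero $u_i-u_j$. Then there is a unique basis of solutions with $Y_i\sim e^{-u_i/z}\Psi_i$ as $z\to0$ in a sector $|\arg z-\phi|<\pi/2+\epsilon$. Number it so that $\operatorname{Im}(e^{-i\phi}u_i)$ decreases. The Stokes matrix $(Y_i(e^{-\pi i}z),Y_j(z))$ is then upper unitriangular.

**Gamma conjecture II** (Galkin–Golyshev–Iritani [GGI]; see also [GI, CDG]). *There is a full exceptional collection $E_1,\dots,E_N$ with $Y_i=y_{E_i}$.*

This refines Dubrovin's conjecture [Du]. Its truth does not depend on $(\tau,\phi)$, because both sides change by mutation [GGI, Remark 4.6.3], [GI, Remark 4.13].

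**Previous results.** Galkin and Iritani [GI], building on [Ir2], gave a $K$-theoretic version for toric Fano manifolds. The conjecture itself is known for:

- projective spaces and type A Grassmannians [GGI, CDG];
- toric Fano manifolds [FZ] (see also [Wu]);
- quadrics [HK];
- del Pezzo surfaces [HKLSu], Milnor hypersurfaces [HKLSo], and a fourfold studied in [Li].

For general $G/P$, full exceptional collections were constructed by Samokhin and van der Kallen [SK]. Convergence and generic semisimplicity were proved by Li, Liu, Yu and Zhang [LLYZ]. These results give the qualitative part of Dubrovin's conjecture, but not the comparison of the two sides.

Call a smooth projective variety *GKM* if a torus acts on it with finitely many fixed points and pairwise linearly independent tangent weights at each of them. Milanov [Mi] proved that the quantum cohomology of such a variety converges, a result announced earlier by Iritani.

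**Main Theorem.** *Let $X$ be a GKM variety, not necessarily Fano.*

1. *The big quantum cohomology of $X$ is generically semisimple.*
2. *$D^b(X)$ has a full exceptional collection.*
3. *Gamma conjecture II holds for $X$.*

**Corollary.** *Gamma conjecture II and all parts of Dubrovin's conjecture hold for every flag variety $G/P$.*

The theorem also covers all smooth projective toric varieties, smooth Schubert varieties, and regular semisimple Hessenberg varieties. Parts 1 and 2 were known for $G/P$ and for toric varieties [Ir1, Ka]. To my knowledge they are new for general GKM varieties.

**Method.** When the equivariant parameter $\lambda$ is large compared with the quantum parameter, the Stokes basis comes from stable envelopes. These form an infinite exceptional collection in $D^b_T(X)$. As $\lambda\to0$ the basis changes by mutations. The difficulty is that an Euler pairing can vanish while the Hom space does not, so the mutated objects need not become exceptional in $D^b(X)$.

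We rule this out by using two complex equivariant parameters. Mutation of objects is single-valued on a Hartogs figure (§5), and therefore inside it (§4). This produces the collection (§6). A difference equation then identifies its asymptotics (§7).

We use stable envelopes [Ok] in the form given by Halpern-Leistner's windows [HL]. The use of difference equations to study Stokes bases follows Tarasov–Varchenko and Cotti–Varchenko, who treated projective spaces [TV, CV]. Section 4 is in the spirit of wall-crossing structures [KS].

## 2. Equivariant quantum cohomology

Pulling back the action along a generic homomorphism, we may assume $T=(\mathbb C^*)^2$. Let $\Lambda$ be the character lattice and let $\lambda\in\operatorname{Lie}T$. We often write $\mu$ for $\mu(\lambda)$. Put $\mathcal D=D^b_T(X)$, and write $E\chi^\mu$ for the twist of $E$ by $\mu\in\Lambda$. The *weights of $E$ at* a fixed point $p$ are the weights of its derived fibre.

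Let $\omega$ be the class of an ample equivariant line bundle. If an invariant curve $C$ joins $p$ to $p'$ and has tangent weight $\alpha$ at $p$, then $\omega_p-\omega_{p'}=d\alpha$ with $d\ge1$. The other tangent weights at $p$ and $p'$ pair off as $\alpha_j$ and $\alpha_j-m_j\alpha$, with $m_j\in\mathbb Z$.

Fix a homogeneous basis of $H_T^*(X)$ over $H_T^*(\mathrm{pt})$ containing $1$ and $\omega$. We take $\tau=\tau'-s\omega$ in its complex span, with $\tau'$ and $q=e^{-s}$ small. The equivariant fundamental solution is $L=(\sum_jL_jq^j)e^{-\tau/z}$ with $L_0=1$. If $\omega\star=\omega+\sum_{i\ge1}\Omega_iq^i$, then
$$(jz+\operatorname{ad}\omega)L_j=-\textstyle\sum_{i\ge1}\Omega_iL_{j-i}.\tag{2.1}$$
For $E\in\mathcal D$ put $y_E=(2\pi)^{-n/2}Lg_E$, where
$$g_E|_p=z^{n/2}\prod_{\alpha\in T_pX}z^{\alpha/z}\,\Gamma(1+\alpha/z)\cdot\sum_\mu\pm e^{2\pi i\mu/z}.$$
The sum is over the weights of $E$ at $p$, signed by cohomological degree. At $\lambda=0$ this is the solution of §1. Homogeneity gives
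$$(z\partial_z+\lambda\partial_\lambda-z^{-1}\mathfrak E\star+\mathsf{Gr})\,y_E=0.\tag{2.2}$$
Unitarity of $L$, the reflection formula for $\Gamma$, and localization give
$$\big(y_E(e^{-\pi i}z),y_{E'}(z)\big)=\textstyle\sum_\mu\chi_{\mathcal D}(E\chi^\mu,E')\,e^{2\pi i\mu/z}.\tag{2.3}$$

We use the following known results. Let $J_p(z)$ be the restriction to $p$ of $L^*1$, where $L^*$ is the adjoint.

**(M1)** [Mi, Theorem 1.1; a form of the Givental–Brown recursion]. We have
$$J_p(z)=e^{-u_p/z}\Big(1+\sum_{C\ni p,\ j\ge1}\frac{r_{C,j}}{z-\alpha/j}\Big),$$
where $u_p=\tau_p+O(q)$ are canonical coordinates and $r_{C,j}=c_{C,j}\,e^{ju_p/\alpha}J_{p'}(\alpha/j)=O(q^{jd})$. The $c_{C,j}$ are explicit rational functions of $\lambda$, and $c_{C,1}=\alpha^{-1}\prod_j\alpha_j^{-m_j}\,(1+O(\alpha))$.

**(M2)** [Mi, Theorem 1.2 and Corollary 1.4]. For $\lambda$ in a dense open set, $J_p$ converges for small $(\tau',q)$, and $(1,y_E)$ has no poles at $z\ne0$.

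**(S)** [Ir3, Theorem 3.14]. For a cocharacter $\eta$, let $\mathcal S_\eta$ substitute $\lambda-z\eta$ for $\lambda$ and multiply the component at $p$ by the rational function $g_{\mathcal O}(\lambda)|_p/g_{\mathcal O}(\lambda-z\eta)|_p$. Then $L\mathcal S_\eta L^{-1}$ is that substitution followed by a matrix $A_\eta$. This matrix is a power series in $\tau'$ and a Laurent series in $q$, with coefficients polynomial in $(\lambda,z)$. At $z=0$ it is quantum multiplication by the Seidel element $S^\eta$, which is multiplicative in $\eta$.

Since $\mathcal S_\eta g_E=g_E$, we obtain
$$y_E(\lambda,z)=A_\eta(\lambda,z)\,y_E(\lambda-z\eta,z).\tag{2.4}$$

**Lemma 2.1.** *The quantum product is holomorphic for small $(\tau',q,\lambda)$. For $q\neq0$, the solution $y_E$ is holomorphic there for $z\ne0$, and $A_\eta^{\pm1}$ is holomorphic there for small $z$.*

*Proof.* The Taylor coefficients of the product of order $j$ in $(\tau',q)$ are polynomials in $\lambda$ of degree $O(j+1)$. By (M2) and Baire's theorem they are bounded by $C^{j+1}$ on some open set. The Bernstein–Walsh inequality then gives such a bound near $\lambda=0$.

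By (2.1), $L$ converges away from the hyperplanes $jz=\omega_p-\omega_{p'}$, $j\ge1$. By (M2) and differentiation in $\tau$, the solution $y_E$ has no pole along these hyperplanes or along the poles of the Gamma factors.

Finally, no factor of $L\mathcal S_\eta L^{-1}$ has a pole on a torus $|\lambda_1|\ll|\lambda_2|\ll|z|\ll1$. The maximum principle for the polynomial coefficients of $A_\eta$ gives convergence on the enclosed polydisc. The inverse of $A_\eta$ is a shift of $A_{-\eta}$. ∎

A **sheet** over $(\tau,\lambda)$ is a character $\mathrm{ev}$ of the quantum algebra together with $\kappa\in(\operatorname{Lie}T)^*$ such that $\mathrm{ev}(S^\eta)=e^{\kappa(\eta)}$ for all $\eta$. Its *value* is
$$v=\kappa(\lambda)-\mathrm{ev}(\mathfrak E).$$
The lattice $\Lambda$ acts freely on sheets by $\kappa\mapsto\kappa+2\pi i\mu$. Over a semisimple point there are $N$ orbits.

Suppose no tangent weight vanishes at $\lambda$, and $q$ is small. Comparing leading terms in $z$ in (S) and (M1), and using homogeneity, shows that the values are
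$$v_{p,\mu}=-u_p+\sum_{\alpha\in T_pX}\alpha(\log\alpha-1)+2\pi i\mu,\tag{2.5}$$
with $\kappa=\partial_\lambda v$. By analytic continuation, on the whole semisimple locus
$$dv=-\mathrm{ev}(d\tau)+\kappa(d\lambda).\tag{2.6}$$

**Proposition 2.2.** *At $\lambda=0$ and generic $\tau$, the eigenvalues of $\mathfrak E\star$ are distinct. In particular, part 1 of the theorem holds.*

*Proof.* Restrict to $\lambda=\ell\eta$, where $\eta$ annihilates no tangent weight. Near a point with $\ell=0$, choose a holomorphic logarithm $W$ of $S^\eta$ in the quantum algebra. Regard $W$ as a vector field in $\tau$.

The eigenvalues of $\ell W-\mathfrak E$ are values of sheets. By (2.6) they are constant along the flow of $\partial_\ell+W$. They are generically distinct, because their $\tau$-differentials are distinct at semisimple points. The flow is transverse to $\ell=0$, so they are generically distinct there too. ∎

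From now on $\tau'$ is fixed and generic, and $s$ is real and large. The eigenvalues $u_1,\dots,u_N$ at $\lambda=0$ are then distinct.

## 3. Helices

Below, $\operatorname{Hom}$ is the total graded Hom, and exceptional objects are taken up to shift. All categories are dg-enhanced.

Let a subgroup $\Lambda'\subset\Lambda$ act on a triangulated category $\mathcal C$ by twists. Let $\Sigma$ be a free $\Lambda'$-set with finitely many orbits. A *level function* is a map $\theta:\Sigma\to\mathbb R$ with $\theta(a+\mu)=\theta(a)+\xi(\mu)$ for a nonzero homomorphism $\xi$.

Write $a\prec b$ if $\theta(a)<\theta(b)$. We also allow ties between different orbits to be broken by an ordering of the orbits. The order is *separating* if elements of different orbits are always comparable.

A **helix** is a generating family of exceptional objects $(E_a)_{a\in\Sigma}$ such that:

- $E_{a+\mu}=E_a\chi^\mu$;
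- $\operatorname{Hom}(E_a,E_b)=0$ unless $a=b$ or $a\prec b$;
- $\bigoplus_{\theta(b)\le c}\operatorname{Hom}(E_a,E_b)$ is finite-dimensional for all $a,c$.

Every object is a finite iterated extension of the $E_a$ with canonical multiplicities. We call the indices that occur its *constituents*.

A *chain* is a sequence of distinct indices with nonzero consecutive Homs. We use two facts.

**(F)** Only finitely many chains start or end at a given index and span a bounded range of levels. Indeed, each step has finitely many choices, positive level increments are bounded below, and the number of consecutive zero increments is bounded.

**(Q)** Let $(E_j)_{j\in I}$ be part of a helix in a subcategory. By the bar description of the dg quotient [Dr], Homs from $A$ to $B$ in $\mathcal C/\langle E_j\rangle$ are computed by a filtered complex. Its graded pieces are $\operatorname{Hom}(A,B)$ and shifts of
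$$\operatorname{Hom}(E_{j_r},B)\otimes\dots\otimes\operatorname{Hom}(A,E_{j_1})$$
for chains in $I$. In particular, after killing part of a helix, the remaining objects still satisfy the exceptionality, vanishing and finiteness conditions.

A **flag** consists of an ordering of the orbits, a filtration $0=\mathcal C_0\subset\dots\subset\mathcal C_m=\mathcal C$ by $\Lambda'$-stable thick subcategories, and objects $G_a\in\mathcal C_i/\mathcal C_{i-1}$ for $a$ in the $i$-th orbit. A helix and any ordering of its orbits induce a flag.

**Lemma 3.1 (Gram–Schmidt).** *If a flag is induced by a helix, then for every separating order with the same $\xi$, up to a positive factor, it is induced by a unique helix for that order.*

*Proof.* Induct on the number of orbits. Let $(E'_b)$ be the required helix in $\mathcal C_{m-1}$. Let $a$ lie in the last orbit and let $A$ lift $G_a$.

Finitely many $b\succ a$ have $\operatorname{Hom}(E'_b,A)\ne0$. For a maximal one, replace $A$ by the cone of the evaluation map. This kills that Hom, and creates new ones only at indices $b'$ with $\operatorname{Hom}(E'_{b'},E'_b)\neq0$. By (F) the process stops. Dually, kill $\operatorname{Hom}(A,E'_b)$ for $b\prec a$. This preserves the first vanishing. We obtain a lift $E'_a$ with
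$$\operatorname{Hom}(E'_b,E'_a)=0\quad(b\succ a),\qquad\operatorname{Hom}(E'_a,E'_b)=0\quad(b\prec a).$$

Let $A,B$ be such lifts for indices $a,a'$ of the last orbit with $\theta(a)\ge\theta(a')$. No chain connects them, so (Q) gives $\operatorname{Hom}(A,B)=\operatorname{Hom}(G_a,G_{a'})$. By (Q) for the original helix, this is $\mathbb C$ if $a=a'$ and zero otherwise. This proves both the helix property and uniqueness. ∎

## 4. A Hartogs theorem

Choose a basis $\beta,\gamma$ of $\Lambda$ such that no tangent weight is proportional to $\beta$, $\gamma$ or $\beta+\gamma$. Put
$$\ell=\beta(\lambda),\qquad w=\gamma(\lambda)/\ell,\qquad\hat\mu=\mu(\lambda)/\ell,\qquad V=v/\ell.$$
Thus $V_{a+\mu}=V_a+2\pi i\hat\mu$, with $\hat\beta=1$ and $\hat\gamma=w$. A point $x=(w,\ell)$ is *real* if $w\in\mathbb R$.

Let $\Delta$ be the set of points where the algebra is not semisimple, or where two sheets in different orbits have the same value. By (2.6), $\ell^2\partial_\ell V=\mathrm{ev}(\mathfrak E)$ at fixed $w$. Since the $u_i$ are distinct, differences of values from different orbits are nonconstant on every line $w=\mathrm{const}$. So $\Delta$ is a countable union of analytic curves and contains no such line. It is locally finite off the real locus.

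A **helix at $x\notin\Delta$ of phase $\varphi\in(-\pi/2,\pi/2)$** is a $\Lambda$-helix in $\mathcal D$, indexed by the sheets, with level function $\operatorname{Im}(e^{-i\varphi}V_a(x))$ and no tie-breaking. It has finitely many nonzero Homs modulo $\Lambda$. It therefore remains a helix when $(x,\varphi)$ is perturbed.

Two helices at $x$ are **equivalent** if each $E'_a$ has the constituent $a$ once, and otherwise only constituents $b$ with $\operatorname{Re}V_b<\operatorname{Re}V_a$. This is an equivalence relation, and it persists at nearby points.

### 4.1. The local system of flags

Let $x\notin\Delta$ be non-real. Translation by $\beta$ preserves $\operatorname{Re}V$, and translation by $\gamma$ shifts it by $-2\pi\operatorname{Im}w$. So the real parts form a discrete set. Call $x$ *generic* if distinct $\mathbb Z\beta$-orbits have distinct real parts.

For generic $x$, let $\mathcal F_x$ be the set of flags in $\mathcal D$ indexed by the $\mathbb Z\beta$-orbits in order of $\operatorname{Re}V$, with the following property: every finite subquotient is induced by a $\mathbb Z\beta$-helix with $\xi(\beta)>0$. These flags are infinite in both directions and need not be exhaustive.

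The sets $\mathcal F_x$ form a local system $\mathcal F$ on the non-real points outside $\Delta$. To define it near such a point $x_0$, group the sheets into *blocks* by $\operatorname{Re}V(x_0)$. At nearby points, the order of the blocks is unchanged, and so is the order by $\operatorname{Im}V$ inside each block.

Take a flag at a generic $x$ near $x_0$. By Lemma 3.1, each block subquotient has a unique helix for the order by $\operatorname{Im}V$ that induces the flag. Reordering its orbits by $\operatorname{Re}V(x')$ gives a flag at any other nearby generic $x'$. This flag lies in $\mathcal F_{x'}$. Indeed, Lemma 3.1 gives a helix on any finite union of consecutive blocks, and by (Q) and uniqueness it restricts to the block helices. The same uniqueness shows that these bijections compose correctly and are compatible with passing to smaller neighbourhoods.

A real point is *regular* if the $N$ orbits have distinct $\operatorname{Re}V$. A helix there induces a flag of length $N$, ordered by $\operatorname{Re}V$, which we call its **real flag**.

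**Lemma 4.1.**

*(a) A helix at $x$ induces a flat section of $\mathcal F$ near $x$. Equivalent helices induce the same section.*

*(b) Two helices of the same phase that induce the same flag at a generic non-real point are equal.*

*(c) Two helices at a regular real point induce the same section nearby if and only if they have the same real flag.*

*Proof.* (a) Filter $\mathcal D$ by $\langle E_a:\operatorname{Re}V_a\le c\rangle$. By (Q), the images of the $E_a$ form helices in the finite subquotients. On a block, the order by level is the order by $\operatorname{Im}V$, so the section is flat. Equivalent helices give the same filtration and the same graded objects.

(b) By Lemma 3.1, $E_a$ and $E'_a$ agree modulo the part of the filtration below $c$, for every $c$. So $E'_a$ has no constituent other than $a$, which occurs once.

(c) Helices with the same real flag are equivalent. For the converse, perturb the phases so that the orders are separating. Use Lemma 3.1 to replace the second helix by an equivalent one with the phase of the first, and apply (a) and (b). ∎

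### 4.2. Extension

Choose $R>0$ small. Then choose $\ell_0>0$ so small that no tangent weight vanishes on $\{|\ell|\le2\ell_0,\ R/2\le|\gamma|\le R\}$. Choose $\phi_0\in(-\pi/2,\pi/2)$ such that the numbers $e^{-i\phi_0}u_i$ have distinct real parts and distinct imaginary parts.

Let $\ell(r)$, $0\le r<1$, be a simple polygonal path in $\{\operatorname{Re}\ell>0,\ |\ell|<2\ell_0\}$. It starts within $s^{-4}$ of $\ell_0$ and tends to $0$ with $\arg\ell\to\phi_0$. Put
$$\mathbb D_r=\{\ell=\ell(r),\ |\gamma|<R\},\qquad\mathcal P=\textstyle\bigcup_r\mathbb D_r.$$
We choose the path generically, so that the following hold.

- **(P1)** Each point of $\Delta\cap\mathcal P$ lies on only one branch of $\Delta$. This branch is smooth and transverse to the disc, and $w\notin\mathbb Q$ at that point.
- **(P2)** Each branch of $\Delta$ meets $\mathbb D_r$ in a real point for only countably many $r$.
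- **(P3)** For $a,b$ in different orbits and any fixed real $w$, the function $\operatorname{Re}(V_a-V_b)$ does not vanish on a subinterval of the path. For $w=0$, neither does $\operatorname{Im}(V_a-V_b)$.

Condition (P1) excludes countably many values of $\ell$. Conditions (P2) and (P3) exclude the lines in the $\ell$-plane that contain a piece of a curve from one of countably many families, each depending on at most one real parameter. These lines form a null set.

A **solution** on an open subset of $\mathcal P$ is a flat section of $\mathcal F$ over its non-real points outside $\Delta$, such that near every real point outside $\Delta$ it is induced on both sides by one helix.

**Theorem 4.2.** *A solution on $\{r<\epsilon\}\cup\{|\gamma|>R/2\}$ extends to $\mathcal P$.*

*Proof.* Use $w|\ell|$ and $r$ as product coordinates on $\mathcal P$. Suppose the solution $\sigma$ has been extended to $r<r_0$. It suffices to extend $\sigma$ to a small box $U$ around each $x_0\in\mathbb D_{r_0}$. The extensions then glue by flatness, because each component of the non-real part of an overlap meets $\{r<r_0\}$ and is not disconnected by $\Delta$. Compactness gives an extension beyond $r_0$.

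If $x_0$ is non-real, then by (P1) the inclusion of $(U\setminus\Delta)\cap\{r<r_0\}$ in $U\setminus\Delta$ is a homotopy equivalence. So the flat section extends.

Now let $x_0=(w_0,r_0)$ be real.

*A limiting helix.* By (P3) and Puiseux expansion, the points $(w_0,r)$ are regular for $r$ slightly less than $r_0$. By Lemma 4.1(c), their real flag is constant.

Choose $\varphi$ generic. Then sheets in different orbits have the same limiting level only if they have the same limiting value. For such a pair, the difference of levels has a fixed sign as $r\uparrow r_0$.

Group the sheets into *clusters* as follows. If $w_0$ is irrational, a cluster consists of the sheets with a given limiting value, and it meets each orbit at most once. If $w_0$ is rational, then $x_0\notin\Delta$, and we take the clusters to be singletons.

Order the sheets by limiting level, breaking ties in a cluster by the signs above. Lemma 3.1 gives a helix $(E_a)$ for this order that induces the real flag. It has finitely many nonzero Homs modulo $\Lambda$. So it is a helix at $(w_0,r)$ for $r$ slightly less than $r_0$, and it induces $\sigma$ there.

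*Transport near $x_0$.* Each cluster is a finite exceptional collection. A nonzero Hom between the categories generated by two different clusters strictly raises the level at $x_0$. Modulo $\Lambda$ there are finitely many such pairs, so these inequalities hold throughout $U$ if $U$ is small.

Let $\Delta_0\subset U$ be the locus of branching or collision inside a cluster. Move along a path in $U\setminus\Delta_0$. Whenever two levels in a cluster cross, mutate the object with larger $\operatorname{Re}V$ through the other. This is the usual braid group action on a finite exceptional collection, so the result depends only on the homotopy class of the path.

Every resulting family is a helix. At a crossing, the helices on the two sides are both helices for slightly perturbed phases, and they are equivalent. We thus obtain a solution on the universal cover of $U\setminus\Delta_0$.

*Trivial monodromy.* By (P1), $\Delta_0$ is empty or is an arc meeting each disc once. In the second case, use (P2) to choose $r<r_0$ for which the intersection point is non-real. Then $\pi_1(U\setminus\Delta_0)$ is generated by a loop based at $(w_0,r)$ that otherwise lies in one open half of $\mathbb D_r$ and avoids $\Delta$.

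Along this loop, the new solution agrees with $\sigma$ by flatness. Since $\sigma$ is single-valued, Lemma 4.1(b) shows that the helix returns to itself. So the new solution descends to $U$. By flatness it agrees with $\sigma$ on both halves of $U\cap\{r<r_0\}$. ∎

## 5. The boundary solution

Put $\delta=s^{-4}$. We construct a solution on the union of $\{|\ell-\ell_0|<\delta\}$ and the collar $\{|\gamma|>R/2\}$.

A *root slope* is a value $w_0\in\mathbb Q$ at which some tangent weight vanishes. Its *near region* is $|\ell-\ell_0|<\delta$, $|w-w_0|<\delta$. The *far region* consists of the collar and the points with $|\ell-\ell_0|<\delta$ and $|w-w_0|>\delta/2$ for all root slopes.

### 5.1. Windows

Let $\xi:\Lambda\to\mathbb R$ be nonzero. The fixed components $F$ of the subtorus annihilated by $\ker\xi$ are points or invariant curves. Let $i:Y_F\to X$ and $\pi:Y_F\to F$ be the Białynicki-Birula cell whose fibres have $\xi$-positive weights. Let $-\nu_F$ be the sum of the $\xi$-values of its normal weights.

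**Lemma 5.1** (cf. [HL, Theorem 2.10]). *Let $\theta_F\in\mathbb R$ be distinct modulo $\xi(\Lambda)$. For $m\in\xi(\Lambda)$, let $\mathcal D_{F,m}$ consist of the objects $E$ such that, for every $F'$, all $\xi$-weights $m'$ of $E|_{F'}$ satisfy*
$$0\le(\theta_{F'}+m')-(\theta_F+m)\le\nu_{F'}.\tag{5.1}$$
*Taking the weight $m$ part of $E|_F$ is an equivalence from $\mathcal D_{F,m}$ to the weight $m$ part of $D^b_T(F)$. Its inverse $\operatorname{Stab}$ sends $A$ to an object equal to $i_*\pi^*A$ near $F$. These categories generate $\mathcal D$, and a nonzero Hom between two different ones raises $\theta_F+m$.*

*Proof.* We recall the argument, since $\xi$ may be irrational. The local cohomology of $A^\vee\otimes B$ along $Y_{F'}$ has $\xi$-weights at most
$$\max\operatorname{wt}B|_{F'}-\min\operatorname{wt}A|_{F'}-\nu_{F'}.$$
The part of this extreme weight is computed on $F'$ from the two extreme weight spaces. This gives semiorthogonality. It also gives full faithfulness on objects satisfying (5.1) that equal $i_*\pi^*A$ near $F$.

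Order the cells so that each is closed in the open union of itself and the earlier ones. Start with $i_*\pi^*A$ and extend across the later cells one at a time.

On such a cell, the lowest weight part of $i^*E$ is a quotient, and the highest weight part of $i^!E$ is a subobject. Take the cone of the corresponding adjoint map. In the first case this replaces the lowest weight $m'$ by weights in $(m',m'+\nu_{F'}]$. In the second case it replaces the highest weight $m'$ by weights in $[m'-\nu_{F'},m')$. Weights move by at least a fixed amount, so finitely many steps achieve (5.1).

The resulting objects generate, by induction on the cells. Semiorthogonality then shows that they exhaust each $\mathcal D_{F,m}$. ∎

The inequalities (5.1) are automatically strict when $F'\ne F$.

### 5.2. The far region

Here all tangent weights have size at least a constant times $\delta$. The classical idempotents therefore have polynomial size in $s$, while $q=e^{-s}$. So (2.5) is valid, with $u_p=\tau_p+O(e^{-s/2})$.

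Let $V^\psi_{p,\mu}=v_{p,\mu}/\ell$, using the branches $\log\alpha=\log\ell+\log\hat\alpha$ with $|\arg\hat\alpha-\psi|<\pi$. For $x\notin\Delta$ and generic $\varphi$, apply Lemma 5.1 with
$$\xi(\mu)=2\pi\operatorname{Re}(e^{-i\varphi}\hat\mu),\qquad\theta_p=\operatorname{Im}\big(e^{-i\varphi}V_{p,0}^{\varphi-\pi/2}\big).$$
Attach $\operatorname{Stab}(\chi^\mu)$ at $p$ to the sheet with value $V^{\varphi-\pi/2}_{p,\mu}$. This is the **stable helix** at $(x,\varphi)$. It is unchanged by small perturbations of $(x,\varphi)$. Condition (5.1) says that every weight $\mu'$ of $E_a$ at $p'$ satisfies
$$\operatorname{Im}\big(e^{-i\varphi}V^{\varphi+\pi/2}_{p',\mu'}\big)\le\operatorname{Im}(e^{-i\varphi}V_a)\le\operatorname{Im}\big(e^{-i\varphi}V^{\varphi-\pi/2}_{p',\mu'}\big).\tag{5.2}$$

Let $x$ be non-real, let $C$ have weight $\alpha$ at $p$, and suppose $e^{-i\psi}\hat\alpha<0$. For either one-sided branch of $\log\hat\alpha$,
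$$\operatorname{Re}\big((V^\psi_{p,0}-V^\psi_{p',0})/\hat\alpha\big)=sd+O(\log s)>0.\tag{5.3}$$
Indeed, the segment from $\hat\alpha_j$ to $\hat\alpha_j-m_j\hat\alpha$ is parallel to the branch cut and disjoint from it. So each pair of normal weights contributes $O(\log s)$.

**Proposition 5.2.** *At a non-real far point outside $\Delta$, all stable helices are equivalent. They therefore define a solution on the far region.*

*Proof.* Perturb $\varphi$ so that all sheets have distinct levels. For $|\psi-\varphi|\le\pi/2$ put
$$h(\psi)=\max\{\operatorname{Re}(e^{-i\psi}V^\psi_{p,\mu}):\mu\text{ is a weight of }E_a\text{ at }p\}.$$
The function $V^\psi_{p,\mu}$ jumps by $2\pi i\hat\alpha$ when $\psi$ increases through a value with $e^{-i\psi}\hat\alpha<0$. So $h$ is continuous.

We claim that $h''+h\ge0$ as a measure. This needs checking only when a maximizer $(p,\mu)$ jumps. Since $x$ is non-real and $X$ is GKM, exactly one weight $\alpha$ at $p$ causes the jump. Let $C$ be its curve. The restriction $E_a|_C$ is a sum of shifted line bundles and torsion sheaves.

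If $\mu$ came from a line bundle, its weight at $p'$ would lie in $\mu+\mathbb Z\alpha$. By (5.3), that weight would give a larger value, which is impossible. So $\mu$ comes from a torsion summand. Such a summand has two weights $\mu_0$ and $\mu_0-j\alpha$ with $j\ge1$, and both are maximizers. The right derivative of the second exceeds the left derivative of the first by $2\pi(j-1)|\hat\alpha|\ge0$. This proves the claim.

By (5.2),
$$\int_{\varphi-\pi/2}^{\varphi+\pi/2}\cos(\psi-\varphi)\,(h''+h)=h(\varphi-\tfrac\pi2)+h(\varphi+\tfrac\pi2)\le0.$$
Hence $h''+h=0$. Since levels are distinct, $h(\psi)=\operatorname{Re}(e^{-i\psi}V_a)$.

No jump occurs at $\psi=0$, so we can label the sheets by pairs $(p,\mu)$ using $V^0_{p,\mu}$. Varying $\psi$ near $0$ shows that every weight $b\ne a$ of $E_a$ has $\operatorname{Re}V_b<\operatorname{Re}V_a$. The weight $a$ occurs once, by the Koszul resolution of $i_*\mathcal O$.

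It follows that, for any object, the constituents of largest real part coincide with the weights of largest real part, with multiplicity. Apply this to the members of another stable helix. ∎

### 5.3. One invariant curve

Fix a root slope $w_0$. Let $\lambda^0$ be the point $(w_0,\ell_0)$, and put $\xi_0(\mu)=2\pi\hat\mu(w_0)$. For weights not vanishing at $\lambda^0$, use arguments near $0$ or $-\pi$.

Near $\lambda^0$ and $q=0$, the quantum algebra splits into factors indexed by the fixed components of $\xi_0$. Consider a component that is a curve $C$, with weight $\alpha$ at $p$. Define
$$\zeta(t)=2\operatorname{arcsinh}(t/2)-2\sqrt{4+t^2}/t,\qquad\text{so that}\quad\zeta'(t)=2\sqrt{4+t^2}/t^2.$$
This is an odd function on the plane slit along $\pm i[2,\infty)$.

**Lemma 5.3.** *After relabelling weights by a fixed line bundle on $C$, there is a holomorphic function $\widetilde Q$ on the near region with the following properties. We have $\log\widetilde Q=-sd+O(1)$, and $\operatorname{Im}\log\widetilde Q$ lies in a fixed compact subset of $(-\pi,\pi)$. With $t=\alpha/\sqrt{\widetilde Q}$, the two orbits of sheets belonging to $C$ have representatives satisfying*
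$$V_1-V_0=\hat\alpha\,(\pi i-\zeta(t)).$$
*For large $t$ with $\operatorname{Re}t>0$, we have $V_0=V_{p,0}$ and $V_1=V_{p',0}$, with $\arg\alpha=\arg t+\arg\sqrt{\widetilde Q}$ and $\arg(-\alpha)=\arg\alpha-\pi$. For $\operatorname{Re}t<0$ the same holds after exchanging $p,p'$, negating $\alpha,t$, and replacing $V_1$ by $V_1-2\pi i\hat\alpha$.*

*Proof.* Put $Q=e^{(\tau_p-\tau_{p'})/\alpha}\prod_j\alpha_j^{-m_j}$. This is $q^d$ times a holomorphic unit. Relabelling by a line bundle changes $\log Q$ by an element of $2\pi i\mathbb Z$. Since $\tau'$ is generic, we may assume $|\operatorname{Im}\log Q|<\pi$ at $\lambda^0$.

Work modulo $q^{d+1}$. Integrate $\log J_p\,dz/2\pi i$ around a small circle that encloses $0$ and $\alpha$ but no pole coming from another curve. By (M1) the result is $-u_p+r_{C,1}$. It is holomorphic across $\alpha=0$, and agrees there with the result for $p'$, because $J_p$ and $J_{p'}$ are restrictions of one class. Hence
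$$u_{p'}-u_p\equiv\alpha f_1-2Q/\alpha+q^df_2\pmod{q^{d+1}}$$
with $f_1,f_2$ holomorphic in $\lambda$.

Now $\partial_s(u_{p'}-u_p)=\sqrt D$, where $D$ is the discriminant of $\omega\star$ on this factor. Since $D$ is holomorphic in $(\lambda,q)$, we get
$$D=d^2\big[\alpha^2(1+O(q))+4Q\,(1+O(\alpha)+O(q))\big].$$

Put $\tilde\zeta=(V_{p,0}-V_{p',0})/\hat\alpha+\pi i$ and $t_0=\alpha/\sqrt Q$. Then $\partial_s\tilde\zeta=\sqrt D/\alpha$, whereas $\partial_s\zeta(t_0)=d\sqrt{1+4/t_0^2}$. By (2.5), the difference $\tilde\zeta-\zeta(t_0)$ tends to $O(\alpha)$ as $s\to\infty$. Integrating in complex $s$, we find that it tends to zero as $\alpha,q\to0$, uniformly for $|t_0|\ge\epsilon$. The maximum principle, applied to $t_0\tilde\zeta$, gives the corresponding convergence near $t_0=0$.

The two branch points satisfy $t_0\to\pm2i$. Two sheets merge at each of them, so there $\alpha(\tilde\zeta-\pi i)=2\pi i\mu$ for a fixed $\mu\in\Lambda$. Letting $\alpha,q\to0$ along the branch locus shows that $\mu$ is a multiple of $\alpha$, and that $\tilde\zeta=\zeta(\pm2i)=\pm\pi i$ exactly.

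So $\tilde\zeta$ and $\zeta$ have singularities of order $3/2$ with the same values, and each has a simple pole at the origin. The branch $t=\zeta^{-1}(\tilde\zeta)$ near $t_0$ is therefore holomorphic, with $t=t_0(1+o(1))$. Set $\widetilde Q=\alpha^2/t^2$. The last assertion follows because $\zeta$ is odd and $V_0+V_1$ is single-valued. ∎

By the formula for $\zeta'$, the function $\zeta$ maps $\{\operatorname{Re}t>0\}$ conformally onto $\{\operatorname{Re}\zeta<0\}\cup\{|\operatorname{Im}\zeta|<\pi\}$. The **eye** is the closure of $\{\operatorname{Re}t\cdot\operatorname{Re}\zeta(t)<0\}$, the region familiar from Bessel asymptotics [Ol, Ch. 10]. It is a disc containing $0$, bounded by two arcs that join the *tips* $\pm2i$. The tips lie in $\Delta$.

We now attach a helix in $D^b_T(C)$ to each $x\notin\Delta$ and each generic phase $\varphi$.

*Outside the eye,* take the stable helix of $C$. The positivity in (5.3) holds here, so the proof of Proposition 5.2 applies.

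*On the eye,* put $Z_\pm=\hat\alpha(\pm\pi i-\zeta(t))$. Away from the tips these are nonzero. Choose their arguments continuously, both equal to $\arg(\sqrt{\widetilde Q}/\ell)$ at $t=0$. They differ by at most $\pi$. So the integers $j_\pm=\lfloor(\arg Z_\pm-\varphi)/\pi\rfloor$ differ by at most one.

For $(j_+,j_-)=(0,0)$ take $E_0=\mathcal O$ and $E_1=\mathcal O(p)$. Modulo twists, the only Homs between distinct members are $E_0\to E_1$ and $E_0\chi^\alpha\to E_1$. They correspond to $Z_+$ and $Z_-$, so this is a helix.

When $e^{-i\varphi}Z_\pm$ crosses the real axis, mutate the member of the corresponding pair with larger real part through the other. The two mutations leading from $(j,j)$ to $(j\pm1,j\pm1)$ commute. By the Euler sequence they again produce line bundles of consecutive degrees. After only one of them, we have a line bundle and the structure sheaf of a fixed point. The self-extension of the latter corresponds to $\pm(Z_+-Z_-)$ and raises the level. So we obtain a helix depending only on $(j_+,j_-)$, and the helices for different phases are equivalent.

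*On the right arc,* $\arg Z_\pm=\arg\hat\alpha\pm\pi/2$ and $|\arg\hat\alpha|<\pi$. So there is a phase with $|\varphi-\arg\hat\alpha|<\pi/2$. For it, $(j_+,j_-)=(0,-1)$, and the helix is $(\mathcal O,\mathcal O_{p'})$. The inequalities
$$\operatorname{Im}(e^{-i\varphi}Z_+)>0>\operatorname{Im}(e^{-i\varphi}Z_-)$$
are exactly (5.1), so this is the stable helix. The left arc is symmetric.

Thus each helix we have attached persists at nearby non-real points outside $\Delta$, and is equivalent there to all helices attached to those points.

### 5.4. The near region

Use only generic phases satisfying
$$|\varphi|\le2s^{-2},\qquad|\operatorname{Re}(e^{-i\varphi}\hat\alpha)|\ge\tfrac12s^{-2}|\hat\alpha|.$$
Such phases exist at every point. They serve all the curves at once, since the weights $\alpha$ vanishing at $w_0$ are proportional. For a component that is a point, use the helix $(\chi^\mu)$.

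Each object $A_a$ of the helix on a component $F$ has a weight $\mu(a)$ such that
$$V_a=s\,\hat\omega_F(w_0)+c_F+2\pi i\,\hat\mu(a)+O(s\delta),$$
where $c_F$ is independent of $s$ and $\hat\omega_F(w_0)$ is real. All weights of $A_a$ lie within $O(s^3)$ of $\mu(a)$. On the eye this holds because $j_\pm$ are bounded. Outside it follows from (5.1), the bound $\zeta=O(s)$, and the choice of phase.

By localization and genericity of $\tau'$, the numbers $\theta_F=\operatorname{Im}c_F$ are distinct modulo $\xi_0(\Lambda)$. Apply Lemma 5.1 to $(\xi_0,\theta_F)$ and put $E_a=\operatorname{Stab}(A_a)$. These functors are exact, commute with twists, and do not depend on $s$.

By Euler sequences, $A_a$ is built from twists of $\mathcal O_F$ and, for a curve, $\mathcal O_F(p)$, by characters within $O(s^3)$ of $\mu(a)$. Consequently the weights of $E_a$ lie within $O(s^3)$ of $\mu(a)$. Likewise, $\operatorname{Hom}(E_a,E_b)\ne0$ implies $|\mu(a)-\mu(b)|=O(s^3)$. In this range,
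$$\frac{\operatorname{Im}\big(e^{-i\varphi}(V_b-V_a)\big)}{\cos\varphi}=\big(\theta_{F'}+\xi_0(\mu(b))\big)-\big(\theta_F+\xi_0(\mu(a))\big)+O(1/s).\tag{5.4}$$
Between different categories $\mathcal D_{F,m}$, the main term is bounded away from zero. So $(E_a)$ is a helix at $x$ when $s$ is large. By §5.3 and exactness of $\operatorname{Stab}$, these helices define a solution on the near region.

On the overlap with the far region, every curve is outside its eye, since the eyes are exponentially small. There $E_a$ satisfies (5.2). At fixed points of $F$ this follows from stability of $A_a$ and the Koszul resolution. At other fixed points it follows from the strict inequalities (5.1) and the estimate behind (5.4). So $(E_a)$ is the stable helix, and the two solutions agree.

By Theorem 4.2 we obtain a solution $\sigma$ on all of $\mathcal P$.

## 6. The exceptional collection

Consider our path on the line $w=0$, which avoids $\Delta$ by (P1). Call a point of it *ordinary* if it is regular and sheets in different orbits have different $\operatorname{Im}V$. By (P3), the other points are isolated. We take the starting point to be ordinary.

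At an ordinary point, let $H(\ell)$ be the helix of phase $0$ that induces the real flag of $\sigma$. At the starting point it is the stable helix.

**Lemma 6.1.** *Let $\ell_\pm$ be ordinary points close to a point $\ell_*$ of the path. Then $H(\ell_+)$ and $H(\ell_-)$ induce the same filtration by $\operatorname{Re}V(\ell_*)$ and have the same images in its graded pieces. In particular, $H(\ell_+)$ is determined by $H(\ell_-)$ and the functions $V_a$ on the line.*

*Proof.* Take a helix at $\ell_*$ that induces $\sigma$. It induces the real flags at both $\ell_\pm$. Among sheets with equal $\operatorname{Re}V(\ell_*)$, its order is the order by $\operatorname{Im}V(\ell_\pm)$. By (Q) and Lemma 3.1, all three helices agree in the graded pieces. These data determine the real flag at $\ell_+$, and hence $H(\ell_+)$. ∎

Near $\lambda=0$, choose sheets $1,\dots,N$ with $V_i=-u_i/\ell+O(1)$ on the line $w=0$. Number them so that $\operatorname{Im}(e^{-i\phi_0}u_i)$ decreases.

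**Proposition 6.2.** *There are $E_1,\dots,E_N\in\mathcal D$ forming a full exceptional collection in $D^b(X)$ such that $H(\ell)=(E_i\chi^\mu)$ for all small ordinary $\ell$.*

*Proof.* The real points of $\mathcal P$ near $\lambda=0$ are regular, by the choice of $\phi_0$. They form a connected set on which $w$ takes every real value. So they share one real flag.

Let $G_i$ be one of its graded objects. By (Q), in its graded piece $\operatorname{Hom}(G_i,G_i)=\mathbb C$. Moreover, if $\mu\neq0$ and $\operatorname{Hom}(G_i,G_i\chi^\mu)\ne0$, then $\hat\mu(w)>0$ for every real $w$. So $\mu$ is a positive multiple of $\beta$.

Now carry out §§4–5 also for the basis $(\beta+\gamma,\gamma)$, making all choices so that they suit both bases. On the line $\gamma=0$, the functions $V_a$ and the starting helix are the same for both. By Lemma 6.1 the real flag near the origin is the same too. So $\mu$ is also a positive multiple of $\beta+\gamma$, which is impossible. Therefore
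$$\textstyle\bigoplus_\mu\operatorname{Hom}(G_i,G_i\chi^\mu)=\mathbb C.\tag{6.1}$$

We construct the $E_i$ in the order of the flag. Suppose those already constructed form an exceptional collection in $D^b(X)$ when ordered by index. Mutate a lift of the next $G_i$ equivariantly through them, until
$$\operatorname{Hom}_X(E_j,E_i)=0\quad(j>i),\qquad\operatorname{Hom}_X(E_i,E_j)=0\quad(j<i).$$
No chain then connects $E_i$ to one of its twists. So (Q) and (6.1) give $\operatorname{Hom}_X(E_i,E_i)=\mathbb C$.

The twists of the $E_i$ generate $\mathcal D$. So the thick subcategory $\langle E_1,\dots,E_N\rangle\subset D^b(X)$ contains all powers of an ample line bundle, and the collection is full.

Finally, $\operatorname{Im}(V_j-V_i)\to+\infty$ for $i<j$ as $\ell\to0$. So $(E_i\chi^\mu)$ is a helix of phase $0$ for small $\ell$. It equals $H(\ell)$ by Lemma 3.1. ∎

This proves part 2 of the theorem.

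## 7. Asymptotics

We stay on the line $\lambda=\ell\eta$, where $\beta(\eta)=1$ and $\gamma(\eta)=0$, and we take sheets modulo $\mathbb Z\gamma$. Put $z=\ell/k$. The function $y_E(k,\ell)$ depends linearly on the class of $E$ in $K=K_{\eta(\mathbb C^*)}(X)\otimes\mathbb C$. Let $\langle\ ,\ \rangle$ be the Euler form of invariant Homs on $K$.

Equations (2.2) and (2.4) become
$$\ell\partial_\ell y=(k\ell^{-1}\mathfrak E\star-\mathsf{Gr})\,y,\qquad y(k+1,\ell)=A_\eta\,y\big(k,\tfrac{k}{k+1}\ell\big).$$
Combining them gives a difference equation at fixed $\ell$:
$$y(k+1)=B(k)\,y(k).\tag{7.1}$$
Here $B$ is holomorphic at $k=\infty$, and $B(\infty)=(S^\eta\star)\exp(-\ell^{-1}\mathfrak E\star)$ has eigenvalues $e^{V_a}$.

The differential equation carries solutions of (7.1) at $\ell$ to solutions at $\ell'$, because the $y_E$ span a fundamental solution of both equations for generic $k$. Locally, it changes norms by a factor of at most $e^{C|\ell-\ell'||k|}$.

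**Lemma 7.1** (cf. Birkhoff [Bi]). *Let $\ell$ be ordinary. For each sheet $a$, equation (7.1) has a holomorphic solution*
$$y_a=e^{kV_a}k^{\rho_a}(f_a+O(1/k))\qquad(\operatorname{Re}k>k_0),$$
*where $f_a$ is an eigenvector of $B(\infty)$.*

*Suppose a holomorphic solution is $O(|e^{kV}|e^{\epsilon|k|})$ on a vertical strip of width one. Then it is a finite combination of the $y_a$ with $|\operatorname{Im}(V_a-V)|\le2\epsilon$. If the bound holds on the half-plane, these sheets also satisfy $\operatorname{Re}V_a\le\operatorname{Re}V+2\epsilon$.*

*Proof.* Diagonalize $B(\infty)$ and substitute $y=e^{kV_a}k^{\rho_a}f$. For suitable $\rho_a$ the equation becomes
$$f(k+1)-\operatorname{diag}(e^{c_j})f(k)=M(k)f(k),$$
where $c_a=0$, $0<\operatorname{Im}c_j<2\pi$ for $j\neq a$, $M=O(k^{-1})$, and $M_{aa}=O(k^{-2})$.

For $j\ne a$, the equation $f(k+1)-e^{c_j}f(k)=g(k)$ is solved by
$$f(k)=\int_{\operatorname{Re}k'=\operatorname{Re}k-1/2}\frac{e^{c_j(k-k'-1)}\,g(k')}{1-e^{2\pi i(k-k')}}\,dk',$$
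extended to the boundary strip by the equation. The kernel decays exponentially, so this operator is bounded on functions that are $O(1/k)$. For $j=a$, use $1-\sum_{m\ge0}g(k+m)$, which takes $O(k^{-2})$ to $1+O(1/k)$. For large $k_0$ the square of the resulting iteration is a contraction. This gives $y_a$, and we may take $y_{a+\beta}=e^{2\pi ik}y_a$.

Any solution is a combination of $N$ of the $y_a$ with $1$-periodic holomorphic coefficients. The bound on the strip restricts their Fourier modes as stated. The last assertion holds because a nonzero periodic function cannot decay as $\operatorname{Re}k\to\infty$. ∎

Say that $e\in K$ has *type $a$* at $\ell$ if $y_e$ is a multiple of $y_a$. If $e,e'$ have types $a,b$, then
$$\operatorname{Im}V_a>\operatorname{Im}V_b\ \Longrightarrow\ \langle e,e'\rangle=0.\tag{7.2}$$
Indeed, (7.1) extends the asymptotic bounds to the imaginary axis. As $k\to-i\infty$, the left side of (2.3) tends to zero. The right side is a Laurent polynomial in $e^{2\pi ik}\to\infty$ with constant term $\langle e,e'\rangle$.

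We also need the linear form of Gram–Schmidt uniqueness.

**(G)** *Let $(e_a)$ and $(e'_a)$ be indexed by a totally ordered set. Suppose both satisfy $\langle e_a,e_b\rangle=0$ for $a\succ b$, and $\langle e_a,e_a\rangle=1$. Suppose each $e'_b$ is a nonzero multiple of $e_b$ plus a finite combination $\varepsilon_b$ of the $e_a$ with $\operatorname{Re}V_a<\operatorname{Re}V_b$. Then every $\varepsilon_b$ is zero.*

To prove this, induct on the finitely many values of $\operatorname{Re}V_b$. For $a$ occurring in $\varepsilon_b$, the vectors $e_a$ and $e'_a$ are proportional. So $\langle e_a,\varepsilon_b\rangle=0$ if $a\succ b$, and $\langle\varepsilon_b,e_a\rangle=0$ if $a\prec b$. If $\varepsilon_b\neq0$, the largest or the smallest such $a$ gives a contradiction.

**Proposition 7.2.** *At every ordinary point, each member $E_a$ of $H(\ell)$ has type $a$.*

*Proof. The starting point.* Let $\operatorname{Im}k\to\pm\infty$ in a vertical strip. The eigenvalues of $jz+\operatorname{ad}\omega$ lie in $\ell(j/k+\mathbb Z)$, so they have modulus at least $j|\ell|/(2|k|)$. By (2.1),
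$$\|Le^{\tau/z}\|\le e^{Cq|k|},$$
with $C$ independent of $s$.

By Stirling's formula, the term of $e^{-\tau/z}g_{E_a}$ belonging to a weight $(p,\mu)$ has size $|\exp(kV^{\mp\pi/2}_{p,\mu})|$, up to a factor $e^{Cq|k|}$. So (5.2) gives
$$y_{E_a}=O\big(|e^{kV_a}|\,e^{C'q|k|}\big).$$
Since $\tau'$ is generic, the numbers $\operatorname{Im}V_a$ are separated by a constant independent of $s$. For large $s$, Lemma 7.1 shows that $E_a$ has type $a$.

*Propagation.* Let $\ell_\pm$ be ordinary points sufficiently close to a point $\ell_*$ of the path, and assume the statement at $\ell_-$. Transport the solution $y_b$ from $\ell_+$ to $\ell_-$ and apply Lemma 7.1. It equals $y_{e_b}$, where $e_b$ is a finite combination of classes from $H(\ell_-)$. The indices $a$ that occur satisfy
$$\operatorname{Im}V_a=\operatorname{Im}V_b,\qquad\operatorname{Re}V_a\le\operatorname{Re}V_b\qquad\text{at }\ell_*.$$
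Since $\ell_*\notin\Delta$, the inequality is strict unless $a=b$. The coefficient of $b$ is nonzero, because the $y_b$ are linearly independent.

By Lemma 6.1, $(e_b)$ is also triangular with respect to $H(\ell_+)$. By (7.2), it is semiorthogonal for the order at $\ell_+$. So (G) shows that $e_b$ is proportional to the class of the corresponding member of $H(\ell_+)$. ∎

**Proof of part 3.** Let $E_1,\dots,E_N$ be the collection of Proposition 6.2, and let $\ell$ be small and ordinary. For an integer $m$, put $z=\ell/m$. Iterating (2.4) gives
$$y_{E_i}(\ell\eta,z)=A_\eta(mz\eta,z)\cdots A_\eta(z\eta,z)\;y_{E_i}(0,z).$$
The factors and their inverses are bounded uniformly in $\ell$ and $m$. By Proposition 7.2, the left side is a multiple of the solution $y_i$ of Lemma 7.1, and by (2.3) this multiple is nonzero. So for large $m$,
$$\tfrac1m\log\|y_{E_i}(0,\ell/m)\|=\operatorname{Re}(-u_i/\ell)+O(1),$$
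with the error bounded independently of $\ell$.

Expand the non-equivariant solution $y_{E_i}$ in the asymptotic basis $(Y_j)$ of phase $\phi_0$. The left side above tends to the largest $\operatorname{Re}(-u_j/\ell)$ that occurs in the expansion. These numbers differ from one another by at least a constant times $1/|\ell|$. Taking $\ell$ small, we conclude that $y_{E_i}$ is a nonzero multiple of $Y_i$ plus terms $Y_j$ with $\operatorname{Re}V_j<\operatorname{Re}V_i$.

Both bases have upper unitriangular Gram matrices for the pairing (2.3). By (G), $y_{E_i}=\pm Y_i$, and a shift of $E_i$ fixes the sign. This proves Gamma conjecture II at $(\tau,\phi_0)$. By mutation it holds at every semisimple point and every admissible phase. ∎

A flag variety is GKM for the action of a maximal torus. By (2.3), the Stokes matrix equals $(\chi(E_i,E_j))$. The central connection matrix has columns $(2\pi)^{-n/2}\widehat\Gamma_X\operatorname{Ch}(E_i)$. This proves the Corollary.
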